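# Isometric embeddings for the Thurston metric

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper classifies the distance-preserving maps between Teichmüller spaces of closed surfaces equipped with Thurston's metric, when the source has genus at least three. All of them come from coverings of surfaces. The target may have any genus, and no differentiability or equivariance is assumed.

### Thurston's metric

Let $S$ be a closed oriented surface of genus $g\ge2$, and let $\mathcal T(S)$ be the space of hyperbolic metrics on $S$ up to isotopy. Thurston [Th] defined
$$d_{\rm Th}(X,Y)=\log\sup_\alpha\frac{\ell_\alpha(Y)}{\ell_\alpha(X)},$$
where $\alpha$ ranges over simple closed curves. He proved that this is an asymmetric metric, equal to the logarithm of the least Lipschitz constant of a map $X\to Y$ homotopic to the identity. An *isometric embedding* is a map $f:\mathcal T(S)\to\mathcal T(S')$ that preserves $d_{\rm Th}$.

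### Coverings

A covering $\pi:S'\to S$, preserving or reversing orientation, induces a pullback map $\pi^*:\mathcal T(S)\to\mathcal T(S')$. It is an isometric embedding, because Lipschitz maps and closed geodesics both lift. We prove the converse.

**Theorem 1.1.** *Let $S$ and $S'$ be closed oriented surfaces of genus $g\ge3$ and $g'\ge2$. Every isometric embedding $f:(\mathcal T(S),d_{\rm Th})\to(\mathcal T(S'),d_{\rm Th})$ equals $\pi^*$ for a covering $\pi:S'\to S$, which is unique up to homotopy.*

**Corollary 1.2.** *Such an embedding exists if and only if $g-1$ divides $g'-1$. Each one is holomorphic or antiholomorphic, and there are finitely many up to the extended mapping class group of $S'$.*

For bijections, Theorem 1.1 is Walsh's analogue [Wa] of Royden's theorem. For the Teichmüller metric, Benirschke and Serván [BS] classified isometric embeddings as covering constructions. To our knowledge, the problem for Thurston's metric has been open whenever the target has larger dimension than the source.

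The statement fails for $g=2$, since covers of the hyperelliptic quotient orbifold give further examples. We do not treat that case, or punctured surfaces.

### Facets and partners

Our starting point is an idea of Dumas, Lenzhen, Rafi and Tao [DLRT, Section 6]. Each simple curve gives a facet of the unit sphere of Thurston's norm. On the punctured torus, they showed that the facets of a Dehn twist family shrink at an exponential rate that reveals the length of the twisting curve.

An embedding need not carry facets onto facets, so we use this idea differently. To each curve on $S$ we attach *partner* curves on $S'$. An exponential estimate for the position of facets (Lemma 4.2) forces the partners of a twist family to twist at the same speed as the family itself. From this we extract an exact trace identity, and then congruent closed paths on the two surfaces. The outcome is the main step toward Theorem 1.1.

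**Theorem 1.3.** *For $f$ as in Theorem 1.1 and almost every $Z\in\mathcal T(S)$, the hyperbolic surfaces $Z$ and $f(Z)$ have a common finite locally isometric cover.*

### Additional notes and references

Infinitesimal and local rigidity were proved for the punctured torus in [DLRT], and for other surfaces by Pan [Pa] and by Huang, Ohshika and Papadopoulos [HOP]. Ohshika and Papadopoulos [OP] determine the combinatorial automorphisms of the unit spheres. These results all compare spaces of equal dimension.

Limits of distance functions, which we use in Section 3, are central to [Wa]. Length identities along twist families appear in [MP] and [BCK]. Our use of filling laminations in Section 6 follows [SS] and [KLS]. The final connectedness argument is modelled on the proof of local rigidity in [DLRT].

## 2. Background

### 2.1 Notation

We write $a\asymp b$ if $a/b$ lies between two positive constants. A subscript on $O(1)$ indicates a parameter on which the bound may depend.

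A *curve* is an essential simple closed curve up to isotopy. A *multicurve* is a finite set of distinct disjoint curves. The space of measured laminations is $\mathcal{ML}(S)$, and $i(\cdot,\cdot)$ is intersection number.

### 2.2 Collars

We use the following standard facts [Bu].

A curve $\eta$ has a collar of half-width at least $\log(1/\ell_\eta)$, and disjoint curves have disjoint collars. A measured lamination that neither crosses nor contains $\eta$ avoids its collar.

If $\ell_\eta\le1$, then $\eta$ belongs to a pants decomposition of bounded length. A dual curve $\nu$ then crosses $\eta$ and satisfies
$$\ell_\nu\le i(\nu,\eta)\big(2\log(1/\ell_\eta)+C_0\big),\tag{1}$$
where $C_0$ depends only on the genus.

### 2.3 The Thurston norm

The supremum defining $d_{\rm Th}$ is attained on $\mathcal{ML}(S)$. The metric is Finsler, with continuous norm
$$\|w\|=\sup_\alpha d\log\ell_\alpha(w).$$
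The *facet* of a curve $\gamma$ is the set of vectors $w$ with $\|w\|=d\log\ell_\gamma(w)=1$. It is nonempty, since it contains the tangent vector of a stretch path [Th].

For $w\in T_X\mathcal T(S)$ with $\|w\|\le1$, define the *deficit*
$$\Delta_w(\gamma)=\ell_\gamma(X)-d\ell_\gamma(w)\ge0 .$$

Finsler metrics are locally bi-Lipschitz to Euclidean ones. By Rademacher's theorem, an isometric embedding is therefore differentiable almost everywhere, and its derivative does not increase norms.

### 2.4 Zigzags

Let $Q$ be a geodesic multicurve on $X$. A *zigzag* for $Q$ is a closed path made of *arcs* and *sites* in alternation. An arc is a geodesic segment of positive length, orthogonal to $Q$ at both ends. At a site, the path travels along $Q$ and then leaves on the opposite side.

The *shift* at a site is the signed distance travelled, counted positively to the left. It does not depend on the direction of travel. A curve crossing $Q$ is homotopic to a zigzag with one site for each crossing. The left Dehn twist about a component $\eta$ adds $\ell_\eta$ to every shift on $\eta$.

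Let $s_1,\dots,s_N$ be the shifts, and let $a_k$ be the length of the arc from site $k$ to site $k+1$. The holonomy is a product of translations along perpendicular axes. So the length $\ell$ of the closed geodesic satisfies
$$2\cosh\frac\ell2=\operatorname{tr}\prod_k\begin{pmatrix}e^{s_k/2}&0\\0&e^{-s_k/2}\end{pmatrix}\begin{pmatrix}\cosh\frac{a_k}2&\sinh\frac{a_k}2\\ \sinh\frac{a_k}2&\cosh\frac{a_k}2\end{pmatrix}.$$
Expanding the trace, with $\rho_k=\tanh(a_k/2)$, gives
$$2\cosh\frac\ell2=\prod_k\cosh\frac{a_k}2\sum_{\sigma\in\{\pm1\}^N}e^{\frac12\sum_k\sigma_ks_k}\prod_{k:\,\sigma_k\ne\sigma_{k+1}}\rho_k.\tag{2}$$
The right side exceeds $2$ for all real $s_k$. Thus (2) defines a length for arbitrary shifts.

**Lemma 2.1.** *Fix $Q$, $X$ and a number $B$. For curves $\gamma$ with $1\le i(\gamma,Q)\le B$, and for every $Y$:*

1. *$\ell_\gamma(Y)=\sum_k\big(a_k(Y)+|s_k(Y)|\big)+O_Y(1)$.*
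2. *At a site on $\eta$, we have $s_k(Y)/\ell_\eta(Y)=s_k(X)/\ell_\eta(X)+O_Y(1)$.*
3. *Each arc determines a weighted curve $\beta_k$, independent of $Y$ and not crossing $Q$, such that $\ell_{\beta_k}(X)\ge a_k(X)-O(1)$ and $\ell_{\beta_k}(Y)\le a_k(Y)+O_Y(1)$.*

*Proof.* The collar lemma bounds the $a_k$ below, so part 1 follows from (2).

For part 2, lift the site to a geodesic $\tilde\eta$. The two adjacent lifts of $Q$ project orthogonally to intervals of bounded length in $\tilde\eta$, centred at the ends of the shift. The boundary homeomorphism from $X$ to $Y$ is monotone and commutes with the deck translation along $\tilde\eta$. It therefore preserves these projections up to bounded error, measured in units of $\ell_\eta$.

For part 3, cut the surface along $Q$. The arc and the boundary circles it touches span a pair of pants. If it touches two circles, let $\beta_k$ be the third boundary curve with weight $1/2$. If it touches one, let $\beta_k$ be the longer on $X$ of the other two. The hexagon and pentagon formulas give the lower bound. For the upper bound, represent $\beta_k$ by a path following the arc and the boundary circles. ∎

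### 2.5 Twist families

Suppose a curve $u$ crosses every component of $Q$. For $\mathbf p\in\mathbb R^Q$, let $F_u(Y,\mathbf p)$ be the length given by (2) after adding $p_\eta\ell_\eta(Y)$ to each shift on $\eta$. For integral $\mathbf p$, this is the length of the image $D^{\mathbf p}u$ of $u$ under the corresponding multitwist.

**Lemma 2.2.** *Fix the signs of the $p_\eta$, and put $x_\eta=e^{-|p_\eta|\ell_\eta(Y)}$. Then*
$$F_u(Y,\mathbf p)=\sum_\eta i(u,\eta)\,|p_\eta|\,\ell_\eta(Y)+\Theta(Y,\mathbf x).$$
*The function $\Theta$ is real-analytic near $\mathcal T\times[0,1]^Q$, and $\partial\Theta/\partial x_\eta>0$ on the face $x_\eta=0$.*

*Proof.* The right side of (2) is $W=\Phi\cdot\prod_\eta x_\eta^{-i(u,\eta)/2}$, where $\Phi$ is a polynomial in $\mathbf x$ with positive coefficients, analytic in $Y$. Also
$$F_u=2\log W+\varphi(W^{-2}),$$
where $\varphi(z)=-2z+O(z^2)$ is analytic for $z<1/4$. This gives the formula and the analyticity.

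Write $\Phi=\Phi_0+\Phi_1x_\eta+\cdots$. If $i(u,\eta)\ge2$, the derivative on the face is $2\Phi_1/\Phi_0>0$. If $i(u,\eta)=1$, it is $2(\Phi_0\Phi_1-\Pi)/\Phi_0^2$, where $\Pi=\prod_{\eta'\ne\eta}x_{\eta'}^{i(u,\eta')}$. This is clearly positive when $\Pi=0$. Otherwise it is positive because $W>2$ for every $x_\eta>0$. ∎

## 3. Pinching and partners

Fix an isometric embedding $f$, and write $Y'=f(Y)$. In this section we attach a multicurve on $S'$ to each multicurve $Q=\{\alpha_1,\dots,\alpha_r\}$ on $S$ and each point $Z\in\mathcal T(S)$.

Call a curve $\eta$ on $S'$ a *partner of $Q$ at $Z$* if
$$\frac{\ell_\eta(Y')}{\ell_\eta(Z')}\le\max_j\frac{\ell_{\alpha_j}(Y)}{\ell_{\alpha_j}(Z)}\qquad\text{for all }Y\in\mathcal T(S).\tag{3}$$
Let $Q^*$ be the set of partners.

Extend $Q$ to a pants decomposition, and measure the Fenchel–Nielsen twists as fractions of the lengths. The *pinching path* $Z_t$ multiplies each $\ell_{\alpha_j}(Z)$ by $e^{-t}$ and leaves the other coordinates unchanged.

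**Lemma 3.1.** *Fix $Y\in\mathcal T(S)$.*

1. *For all large $t$, we have $e^{d_{\rm Th}(Z_t,Y)}=e^t\max_j\ell_{\alpha_j}(Y)/\ell_{\alpha_j}(Z)$.*
2. *As $t\to\infty$, we have $\ell_\mu(Z_t)/2t\to i(\mu,Q)$ uniformly on compact subsets of $\mathcal{ML}(S)$. Consequently $e^{d_{\rm Th}(Y,Z_t)}/2t\to\max_\mu i(\mu,Q)/\ell_\mu(Y)$.*

*Proof.* Let $C_t\sub Z_t$ be the union of the subcollars about the $\alpha_j$ bounded by circles of length $1$. The complement of $C_t$ converges smoothly to a compact surface, and the twist fractions are constant. Hence there are maps $Z_t\to Y$, homotopic to the identity, with two properties:

- They are uniformly Lipschitz outside $C_t$.
- On each subcollar, they project orthogonally to the core and then map it at constant speed onto the geodesic $\alpha_j\subset Y$.

For large $t$, their Lipschitz constant is $\max_j\ell_{\alpha_j}(Y)/\ell_{\alpha_j}(Z_t)$. This proves part 1.

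For each curve $\gamma$, we have the standard estimate $\ell_\gamma(Z_t)=2t\,i(\gamma,Q)+O_\gamma(1)$. So $Z_t$ converges to $Q$ in Thurston's compactification. The convergence in part 2 is then uniform on compact sets, by continuity of intersection number for currents [Bo]. ∎

In particular, there is $t_0$ such that $d_{\rm Th}(Z_t,Z)=t$ for $t\ge t_0$. Every $\mu\in\mathcal{ML}(S')$ thus satisfies
$$\ell_\mu(Z_t')\ge e^{-t}\ell_\mu(Z')\qquad(t\ge t_0).\tag{4}$$

**Lemma 3.2.** *If $\ell_\mu(Z_t')=O(e^{-t})$, then $\mu$ is a weighted multicurve.*

*Proof.* By Lemma 3.1, $\ell_\gamma(Z_t')\le Ct\,\ell_\gamma(Z')$ for every curve $\gamma$ and all large $t$.

Let $E_t$ be the set of curves shorter than $e^{-t/4}$ on $Z_t'$. For $\eta\in E_t$, the collar lemma gives $i(\eta,\gamma)\le2C\ell_\gamma(Z')$. Applying this to a finite filling collection of curves $\gamma$ confines $\eta$ to a finite set. So $E_t$ equals a fixed multicurve $E$ along a sequence $t\to\infty$.

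Since $\ell_\mu(Z_t')\to0$, the lamination $\mu$ does not cross $E$. Let $\mu_0$ be its part off $E$. This part avoids the collars of $E$, so it lies where the injectivity radius is at least $5r$, with $r=e^{-t/4}/10$.

A geodesic segment of length $r$ has $\mu_0$-measure at most $\ell_{\mu_0}(Z_t')/r$. Indeed, the leaf segments of length $r$ centred on it are disjoint. For every curve $\gamma$, it follows that
$$i(\mu_0,\gamma)\le\Big(\frac{\ell_\gamma(Z_t')}r+1\Big)\frac{\ell_{\mu_0}(Z_t')}r=O_\gamma(te^{-t/2}).$$
Hence $\mu_0=0$. ∎

**Proposition 3.3.**

1. *If $\ell_\mu(Z_t')\le e^{-t}\ell_\mu(Z')$ for all $t\ge t_0$, then $\mu$ is supported on $Q^*$.*
2. *The set $Q^*$ is a nonempty multicurve, and its components give equality in (4).*
3. *If $Q$ is a single curve $\alpha$ and $\eta\in Q^*$, then $\ell_\eta(Z')\le C_1\ell_\alpha(Z)$, where $C_1$ depends only on $g'$.*

*Proof.* In part 1, $\mu$ is a weighted multicurve by Lemma 3.2. By (4), each component $\eta$ gives equality in (4). Then
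$$\ell_\eta(Y')\le e^{d_{\rm Th}(Z_t,Y)}e^{-t}\ell_\eta(Z'),$$
and Lemma 3.1 turns this into (3).

For part 2, the inequalities (3) and (4) give the equality. Partners therefore become short simultaneously, so they are disjoint.

To find a partner, let $\mu_t$ realize $d_{\rm Th}(Z_t',Z')=t$, normalized by $\ell_{\mu_t}(Z')=1$. For fixed $s$ and large $t$,
$$\ell_{\mu_t}(Z_s')\le e^{d_{\rm Th}(Z_t,Z_s)}e^{-t}=e^{-s}.$$
Any accumulation point of the $\mu_t$ satisfies the hypothesis of part 1.

For part 3, put $c=\ell_\eta(Z')/\ell_\alpha(Z)$. Fix a large $s$, and let $\epsilon=\ell_\alpha(Z_s)$. Then $\eta$ has length $c\epsilon$ on $Z_s'$. Choose a dual curve $\nu$ there as in (1).

As $t\to\infty$, the collar lemma gives $\ell_\nu(Z_t')\ge(2t-O(1))\,i(\nu,\eta)$. Lemma 3.1 and the collar of $\alpha$ in $Z_s$ give
$$\lim_{t\to\infty}\frac{e^{d_{\rm Th}(Z_s,Z_t)}}{2t}\le\frac1{2\log(1/\epsilon)}.$$
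Comparing the stretch of $\nu$ with this bound, we obtain
$$2\log(1/c\epsilon)+C_0\ge2\log(1/\epsilon).$$
Hence $c\le e^{C_0/2}$. ∎

## 4. Partners of a twist family

Let $P=\{\alpha_1,\dots,\alpha_m\}$ be a pants decomposition of $S$. Let $Z$ be a point where $f$ is differentiable, with derivative $L$. All partners are taken at $Z$. We abbreviate $\ell_j=\ell_{\alpha_j}(Z)$, and $\ell_\eta=\ell_\eta(Z')$ for $\eta\in P^*$.

Fix a curve $v$ that crosses every $\alpha_j$. For $\mathbf y\in\mathbb R^m$, let $\Lambda(\mathbf y)$ be the length given by (2) for the zigzag of $v$ on $Z$, after adding $y_j$ to each shift on $\alpha_j$.

A *labelled zigzag* is a zigzag on $Z'$ for a submulticurve $I\subset P^*$, together with a label $j(\eta)\in\{1,\dots,m\}$ and a sign $\varepsilon_\eta$ for each $\eta\in I$. Define $\Lambda'(\mathbf y)$ by adding $\varepsilon_\eta y_{j(\eta)}$ to each shift on $\eta$. The goal of this section is the following identity.

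**Theorem 4.1.** *There are a labelled zigzag and a positive rational number $c$ such that $\Lambda'(\mathbf y)=c\Lambda(\mathbf y)$ for all $\mathbf y\in\mathbb R^m$. Moreover, $\ell_\eta/\ell_{j(\eta)}$ is rational for every $\eta\in I$.*

We begin with the facet estimate, which holds on any closed surface.

**Lemma 4.2.** *Fix $X$, a multicurve $Q$, and a curve $u$ crossing every component of $Q$. There is a constant $T$ with the following property. If $\mathbf p\in\mathbb Z^Q$, if $w$ lies in the facet of $D^{\mathbf p}u$ at $X$, and if $|p_\eta|\ge T$, then*
$$\Delta_w(\eta)\asymp|p_\eta|\,e^{-|p_\eta|\ell_\eta(X)}.$$
*The constants are independent of $\mathbf p$ and $w$.*

*Proof.* Put $p=|p_\eta|$ and $\gamma_p=D^{\mathbf p}u$. Let $\gamma_{p\pm1}$ be the curves obtained by increasing or decreasing $|p_\eta|$ by one. By Lemma 2.2,
$$\ell_{\gamma_{p+1}}-\ell_{\gamma_p}=i(u,\eta)\,\ell_\eta-h_p,\qquad h_p(Y)=x_\eta\,G(Y,\mathbf x),$$
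where $G$ is analytic and is positive on the face $x_\eta=0$.

We have $\Delta_w(\gamma_p)=0$ and $\Delta_w(\gamma_{p\pm1})\ge0$. Therefore
$$h_p-dh_p(w)\ \le\ i(u,\eta)\,\Delta_w(\eta)\ \le\ h_{p-1}-dh_{p-1}(w).\tag{5}$$
The numbers $|p_{\eta'}|x_{\eta'}$ are bounded for all $\eta'\in Q$, so differentiation gives
$$h_p-dh_p(w)=e^{-p\ell_\eta(X)}\big(p\,G\,d\ell_\eta(w)+O(1)\big).$$
The right inequality in (5) is now the desired upper bound. For large $p$, it implies $d\ell_\eta(w)\ge\ell_\eta(X)/2$. The left inequality then gives the lower bound. ∎

For $\mathbf n\in\mathbb N^m$, put $v_{\mathbf n}=D^{\mathbf n}v$, and choose a partner $v'_{\mathbf n}$ of the single curve $v_{\mathbf n}$. By Proposition 3.3, there is $c_{\mathbf n}\le C_1$ such that
$$\ell_{v'_{\mathbf n}}(Y')\le c_{\mathbf n}\ell_{v_{\mathbf n}}(Y)\quad\text{for all }Y,\text{ with equality at }Y=Z.\tag{6}$$

**Lemma 4.3.** *The curves $v'_{\mathbf n}$ lie in finitely many orbits of the group generated by the Dehn twists about $P^*$.*

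*Proof.* Let $Z_t$ be the pinching path for $P$. Apply (6) at $Z_t$, divide by $2t$, and let $t\to\infty$. The collar lemma gives
$$i(v'_{\mathbf n},P^*)\le C_1\,i(v,P).$$

For fixed $t$, Lemma 2.2 gives $\ell_{v_{\mathbf n}}(Z_t)=e^{-t}\ell_{v_{\mathbf n}}(Z)+O_t(1)$. So $\gamma=v'_{\mathbf n}$ satisfies, uniformly in $\mathbf n$,
$$\ell_\gamma(Z_t')\le e^{-t}\ell_\gamma(Z')+O_t(1)\qquad(t\ge t_0).\tag{7}$$

Suppose $v'_{\mathbf n}$ crosses $P^*$, and consider its zigzag. By Lemma 2.1 and Proposition 3.3, its shifts scale by $e^{-t}$ from $Z'$ to $Z_t'$, up to $O_t(1)$. Subtracting them from (7) yields
$$\sum_ka_k(Z_t')\le e^{-t}\sum_ka_k(Z')+O_t(1).$$
Take the weighted curves $\beta_k$ of Lemma 2.1, with $X=Z'$. Their total length satisfies (7). By (4), each $\beta_k$ satisfies (7) separately.

Let $\mathcal B$ consist of all these $\beta_k$, together with the $v'_{\mathbf n}$ that do not cross $P^*$. If $\mathcal B$ had unbounded lengths on $Z'$, a normalized sequence in it would converge to a nonzero lamination. By (7) and Proposition 3.3, this limit would be supported on $P^*$. But long curves that do not cross $P^*$ avoid its collars, a contradiction.

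Thus the noncrossing curves form a finite set, and the crossing curves consist of boundedly many arcs of bounded length. A fixed system of arcs can be joined into a simple curve in only finitely many ways, up to twists about $P^*$. ∎

*Proof of Theorem 4.1.* Differentiating (6) at $Z$ gives
$$L^*d\log\ell_{v'_{\mathbf n}}=d\log\ell_{v_{\mathbf n}}.\tag{8}$$
For $\eta\in P^*$, differentiating (3) gives $d\log\ell_\eta(Lw)\le\max_jd\log\ell_{\alpha_j}(w)$ for every $w$. By separation of convex sets,
$$L^*d\log\ell_\eta=\sum_jb_{\eta j}\,d\log\ell_{\alpha_j},\qquad b_{\eta j}\ge0,\quad\sum_jb_{\eta j}=1.\tag{9}$$

Choose a large integer $N$ such that $N\ell_j\in\mathbb Z\ell_\eta$ whenever $\eta\in P^*$ and $\ell_j/\ell_\eta$ is rational. We consider only $\mathbf n\in(N\mathbb Z_{>0})^m$.

*Step 1: the twisting is nearly linear.* By Lemma 4.3, we can write $v'_{\mathbf n}=D^{\mathbf p}u$ with $u$ in a finite set. Here $\mathbf p$ is indexed by the components of $P^*$ that $u$ crosses.

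Take $w$ in the facet of $v_{\mathbf n}$. By (8), $Lw$ lies in the facet of $v'_{\mathbf n}$. By (9),
$$\Delta_{Lw}(\eta)/\ell_\eta=\sum_jb_{\eta j}\,\Delta_w(\alpha_j)/\ell_j .$$
Apply Lemma 4.2 on both surfaces. Whenever $|p_\eta|$ exceeds a fixed constant $T$, we obtain
$$|p_\eta|e^{-|p_\eta|\ell_\eta}\asymp\max_{j:\,b_{\eta j}>0}n_je^{-n_j\ell_j}.$$
The function $s-\log s$ is bi-Lipschitz on $[2,\infty)$. So, for some index $j(\eta)$,
$$|p_\eta|=n_{j(\eta)}\ell_{j(\eta)}/\ell_\eta+O(1).\tag{10}$$
Let $I$ be the set of these $\eta$. Absorb the other twists into $u$, which still ranges over a finite set. From now on $F_u$ refers to the multicurve $I$. If $I$ is empty, it means $\ell_u$.

*Step 2: the twisting is linear on a grid.* Fix $\delta<1/2$ such that $\delta\ell_\eta/\ell_j<1/10$ for all $\eta$ and $j$. Colour $\mathbf n$ by the following data:

- the curve $u$ and the multicurve $I$;
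- the labels $j(\eta)$ and the signs $\varepsilon_\eta$ of the $p_\eta$;
- for each $\eta$, a half-open interval of length $\delta$, from a fixed partition of $\mathbb R$, containing the error in (10).

There are finitely many colours. Gallai's theorem [GRS] states that a finite colouring of $\mathbb N^m$ contains a monochromatic homothetic copy of any finite set. So, for any $K$, there is a monochromatic grid
$$\mathbf n=\mathbf n^0+\kappa\mathbf k,\qquad\mathbf k\in\{0,\dots,K\}^m.$$

Along this grid, the increments of $|p_\eta|$ in direction $j(\eta)$ are integers within $\delta$ of $\kappa\ell_{j(\eta)}/\ell_\eta$. Hence they all equal one integer $e_\eta$. The increments in the other directions vanish. Thus
$$p_\eta=p_\eta^0+\varepsilon_\eta e_\eta k_{j(\eta)},\qquad q_\eta:=\frac{e_\eta\ell_\eta}{\kappa\,\ell_{j(\eta)}}\in(0.9,\,1.1).\tag{11}$$

For real $(\mathbf n,\mathbf p)$, equation (8) makes sense in the form
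$$L^*d\log F_u(\cdot,\mathbf p)=d\log F_v(\cdot,\mathbf n).\tag{12}$$
By (2), its solution set is real-analytic and definable in the real exponential field. That structure is o-minimal [Wi], so intersections of this set with lines have a uniformly bounded number of components. By analyticity, a line containing sufficiently many solutions consists of solutions.

Choose $K$ above this bound for all the finitely many pairs $(u,I)$. Applying the bound in one coordinate direction at a time, we find that (12) holds for every $\mathbf k\in\mathbb R^m$.

*Step 3: the ratio of lengths is constant.* Let $R(\mathbf k)=F_v(Z,\mathbf n)$ and $R'(\mathbf k)=F_u(Z',\mathbf p)$. Let $w$ be the Fenchel–Nielsen twist vector along $\alpha_1$, and put $U=dF_v(w)$ and $U'=dF_u(Lw)$. Then (12) gives
$$RU'=R'U.$$

Restrict to a ray $\mathbf k=r\mathbf k_0$, where $\mathbf k_0$ has positive coordinates and $r\to\infty$. Call a function of $r$ an *exponential series* if it is a convergent power series in finitely many decaying exponentials. Such a function either vanishes identically or is asymptotic to $Ce^{-\theta r}$, with $C\ne0$ and $\theta\ge0$.

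By Lemma 2.2, $R=Ar+B$ and $R'=A'r+B'$, where $A>0$ and $A'$ are constants and $B,B'$ are exponential series. We have $d\ell_{\alpha_j}(w)=0$ for all $j$, and so $d\ell_\eta(Lw)=0$ by (9). Hence $U$ and $U'$ are exponential series too. Also $|U|\to i(v,\alpha_1)>0$. The identity
$$r(AU'-A'U)+(BU'-B'U)=0$$
forces $AU'=A'U$.

So $R'/R$ is constant for large $r$. By analyticity, it equals its value $c>0$ at $\mathbf k=0$ along the whole ray. Therefore $R'=cR$ on an open cone, and hence everywhere. In particular, $I$ is nonempty.

*Step 4: the speeds agree.* Put $y_j=\kappa k_j\ell_j$. The shifts of $v$ on $\alpha_j$ vary by $y_j$, and those of $u$ on $\eta$ vary by $\varepsilon_\eta q_\eta y_{j(\eta)}$. Comparing linear terms in $R'=cR$ gives
$$\sum_{\eta:\,j(\eta)=j}q_\eta\,i(u,\eta)=c\,i(v,\alpha_j).\tag{13}$$
The constant terms also agree. Now set every $y_j=y$ and let $y\to\infty$. Lemma 2.2 gives
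$$\sum_\eta C_\eta e^{-q_\eta y}=Ce^{-y}+O(e^{-1.8y}),$$
with $C>0$ and all $C_\eta>0$. Hence every $q_\eta$ equals $1$. By (11) and (13), the numbers $\ell_\eta/\ell_{j(\eta)}$ and $c$ are rational.

Finally, move the origin of $\mathbf y$ to the point where $\mathbf n=0$. This changes each shift on $\eta$ by $n^0_{j(\eta)}\ell_{j(\eta)}$, up to sign. By the choice of $N$, that is an integer multiple of $\ell_\eta$. So the result is still a zigzag on $Z'$, and it satisfies $\Lambda'=c\Lambda$. ∎

## 5. Recognizing a zigzag from its length

Since $g\ge3$, we may choose $P$ so that its dual graph has no loops or multiple edges. Each $\alpha_j$ then has four distinct neighbouring curves, two on each side. A neighbour $\alpha_k$ is joined to $\alpha_j$ by a unique *seam*, the simple common perpendicular inside their shared pair of pants. Let $a_{jk}$ be its length, and put
$$\rho_{jk}=\tanh(a_{jk}/2),\qquad\lambda_j=e^{\ell_j/2}.$$

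Call $Z$ *generic* if:

- **(G1)** $f$ is differentiable at $Z$.
- **(G2)** Whenever two closed geodesics have a rational length ratio on $Z$, that ratio is constant on $\mathcal T(S)$.
- **(G3)** For each $j$, the five numbers $\lambda_j$ and $\rho_{jk}$ are algebraically independent over $\mathbb Q$.

Almost every $Z$ is generic. Condition (G2) excludes countably many proper analytic subsets. So does (G3): a right-angled hexagon is determined by three consecutive sides, so these five functions vary independently.

Call a curve $v$ *balanced* if its intersection numbers with $P$ satisfy the strict triangle inequalities in every pair of pants. All arcs of its zigzag are then seams. The two seam endpoints on one side of $\alpha_j$ are antipodal. Thus every shift $s$ on $\alpha_j$ satisfies $e^{-s}\in e^{-\tau_j}\lambda_j^{\mathbb Z}$, for a fixed real number $\tau_j$.

**Theorem 5.1.** *Let $Z$ be generic and let $v$ be balanced. There are a zigzag for $P$ on $Z$, made of seams and homotopic to a power of $v$, and a zigzag for $P^*$ on $Z'$, such that:*

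1. *Corresponding arcs have equal lengths.*
2. *Corresponding shifts are equal, up to one overall sign.*
3. *Corresponding sites lie on curves whose lengths have rational ratio.*

*Proof.* Apply Theorem 4.1. Since $c$ is rational, we can repeat the two zigzags suitable numbers of times so that $\Lambda'=\Lambda$. The two expressions (2) are then equal as Laurent polynomials in the variables $e^{y_j/2}$. In particular, every label occurs on $Z'$.

In the expression for $Z'$, multiply the variable $\sigma$ at each site by the sign $\varepsilon$ of that site. Up to a constant factor, the expression keeps the form (2). Each shift $s'$ is replaced by $\varepsilon s'$. Each arc has a weight $r$, equal to $\tanh(a'/2)$ if the signs at its ends agree and to $\coth(a'/2)$ otherwise.

Fix $j$. For every other label $k$, choose $\sigma_k=\pm1$ and extract the coefficient of the corresponding extreme power of $e^{y_k/2}$. This sets all the variables at sites labelled $k$ equal to $\sigma_k$. What remains is a constant times a power of $e^{y_j/2}$ times a polynomial in $z=e^{-y_j}$. Normalize that polynomial to have constant term $1$.

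On $Z$, consecutive sites have different labels, so the polynomial is
$$\prod_{\text{sites on }\alpha_j}\big(1+z\,e^{-s}\rho_{jk}^{\sigma_k}\rho_{jl}^{\sigma_l}\big).\tag{14}$$
In each factor, $s$ is the shift, and $k\ne l$ are the labels of the adjacent sites. The curves $\alpha_k$ and $\alpha_l$ lie on opposite sides of $\alpha_j$.

On $Z'$, the polynomial has one factor for each maximal block of consecutive sites labelled $j$. Consider a block of $h$ sites, preceded by label $k$ and followed by label $l$. Its factor $\Psi_{\sigma_k\sigma_l}(z)$ has degree $h$. It is the normalized $(\sigma_k,\sigma_l)$ entry of
$$M(z)=H_0\begin{pmatrix}1&0\\0&b_1z\end{pmatrix}H_1\cdots\begin{pmatrix}1&0\\0&b_hz\end{pmatrix}H_h,\qquad H_e=\begin{pmatrix}1&r_e\\r_e&1\end{pmatrix},$$
where $b_e=e^{-\varepsilon s'_e}$ and $r_e\ne1$.

*The adjacent labels.* Every linear factor of $\Psi_{\sigma_k\sigma_l}$ occurs in (14). Suppose such a factor involves $\rho_{jk'}$ with $k'\notin\{k,l\}$. Changing $\sigma_{k'}$ leaves $\Psi_{\sigma_k\sigma_l}$ unchanged. But by (G3), it removes that factor from (14), a contradiction.

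So $k\ne l$, and $\alpha_k,\alpha_l$ are neighbours of $\alpha_j$ on opposite sides. For $\sigma,\sigma'=\pm1$, we have
$$\Psi_{\sigma\sigma'}(z)=\prod_{e=1}^h\big(1+z\,u_{e\sigma\sigma'}\,\rho_{jk}^\sigma\rho_{jl}^{\sigma'}\big),\tag{15}$$
where each $u_{e\sigma\sigma'}$ equals $e^{-s}$ for a site of $v$ on $\alpha_j$ between these two seams.

*Each block is a single site.* The matrix $M(0)$ has rank one and positive entries, and $\det M(z)$ is a nonzero multiple of $z^h$. Hence
$$\Psi_{++}\Psi_{--}-\Psi_{+-}\Psi_{-+}=Cz^h.$$
By (15), the coefficient of $z$ on the left is
$$\sum_{\sigma,\sigma'}\sigma\sigma'\rho_{jk}^\sigma\rho_{jl}^{\sigma'}\sum_eu_{e\sigma\sigma'}.$$
Each inner sum is positive and lies in $e^{-\tau_j}\mathbb Z[\lambda_j^{\pm1}]$. By (G3), the coefficient is nonzero. Thus $h=1$.

*Arcs and shifts.* Now (15) reads
$$b_1r_0^\sigma r_1^{\sigma'}=u_{1\sigma\sigma'}\rho_{jk}^\sigma\rho_{jl}^{\sigma'}.$$
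Comparing the two values of $\sigma$ gives $\log(r_0/\rho_{jk})\in\frac14\ell_j\mathbb Z$. The same argument at the other end of this arc gives $\log(r_0/\rho_{jk})\in\frac14\ell_k\mathbb Z$. By (G2), $\ell_j/\ell_k$ is irrational, so $r_0=\rho_{jk}$.

In particular $r_0<1$. So the signs at the ends of the arc agree, and the arc has length $a_{jk}$. This applies to every arc, so all the signs equal one $\varepsilon$. It also follows that $b_1=u_{1++}$. That is, $\varepsilon s'$ is the shift of a site of $v$ between the seams $jk$ and $jl$.

A seam is determined by the labels at its ends. We can therefore copy the zigzag on $Z'$ to $Z$, one site at a time, and the copy closes up. By (2), its closed geodesic $\gamma$ has length $\Lambda'(0)=\Lambda(0)$, an integer multiple of $\ell_v(Z)$.

By (G2), $\ell_\gamma/\ell_v$ is constant on $\mathcal T(S)$. Pinching $v$ alone makes $\gamma$ arbitrarily short, so $\gamma$ is a power of $v$. ∎

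## 6. Commensurability and rigidity

### 6.1 A common cover

*Proof of Theorem 1.3.* Let $Z$ be generic. Consider the space of triples $(z,z',\phi)$, where $\phi:T_zZ\to T_{z'}Z'$ is a linear isometry. It is foliated by graphs of local isometries. Each leaf is a complete hyperbolic surface that covers both $Z$ and $Z'$ by local isometries.

An oriented seam on $Z$, an oriented geodesic arc of the same length on $Z'$, and an orientation sign determine an arc in one leaf. Take all the arcs obtained in this way whose projection to $Z'$ is orthogonal to $P^*$ at both ends. There are finitely many, since their lengths are bounded.

At each endpoint, add the perpendicular geodesic in the leaf if it is closed. This geodesic projects to a component of $P$ and to a component of $P^*$. It is closed whenever their lengths have rational ratio. The result is a finite graph $G$ contained in finitely many leaves. By Theorem 5.1, some power of every balanced curve lifts to a loop in $G$.

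The strict triangle inequalities define a nonempty open subset of $\mathcal{ML}(S)$. Choose a minimal filling lamination $\mu$ in it, and balanced curves $v_n$ converging projectively to $\mu$. After passing to a subsequence, their powers lift to one component $G_0$ of $G$. Let $H$ be the image of $\pi_1(G_0)$ in $\pi_1(S)$.

Suppose $H$ has infinite index. By Scott's theorem [Sc], the finitely generated group $H$ is the fundamental group of an incompressible subsurface of a finite cover $\hat S$. This subsurface is proper. Hence there is a curve $\delta$ on $\hat S$ that does not cross some component $\hat v_n$ of the preimage of each $v_n$.

A normalized limit of the $\hat v_n$ is a nonzero measured lamination supported on the preimage $\hat\mu$ of $\mu$, and it does not cross $\delta$. But $\hat\mu$ carries a transverse measure of full support, and its complementary regions are discs. So $\hat\mu$ is minimal and filling, a contradiction.

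Thus $H$ has finite index, and the leaf containing $G_0$ is a finite cover of $Z$. Being compact, it is also a finite cover of $Z'$. ∎

### 6.2 The global statement

Let $\mathcal T^\circ\subset\mathcal T(S)$ be the set of surfaces whose Fuchsian group equals its own commensurator in $\operatorname{Isom}(\mathbb H^2)$. For $g\ge3$, its complement lies in a countable union of submanifolds of codimension at least two. This follows from three known facts:

- There are countably many arithmetic surfaces, and every nonarithmetic lattice has discrete commensurator [Ma].
- For $g\ge3$, every Fuchsian group properly containing a surface group of genus $g$ has a Teichmüller space of smaller complex dimension [Gr, Si].
- The fixed locus of an orientation-reversing isometry has half the dimension of $\mathcal T(S)$.

In particular, $\mathcal T^\circ$ is connected and has full measure.

*Proof of Theorem 1.1.* For each homotopy class of coverings $\pi:S'\to S$, let
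$$E_\pi=\{X\in\mathcal T(S):f(X)=\pi^*X\}.$$
These sets are closed. They also form a locally finite family. Indeed, if $E_\pi$ meets a given compact set, then $\pi$ is homotopic to a map of bounded Lipschitz constant between two fixed metrics. There are only finitely many such classes.

Let $Z\in\mathcal T^\circ$ be generic. By Theorem 1.3, a conjugate of the Fuchsian group of $Z'$ is commensurable with the group of $Z$. It lies in the commensurator, and hence in the group of $Z$ itself. So $Z\in E_\pi$ for some $\pi$. The union of the $E_\pi$ is closed and has full measure, so it is all of $\mathcal T(S)$.

Suppose $X\in\mathcal T^\circ$ lies in both $E_{\pi_1}$ and $E_{\pi_2}$. Then $\pi_1$ and $\pi_2$ are homotopic to locally isometric coverings $X'\to X$. Their lifts to $\mathbb H^2$ differ by an element of the commensurator, so these coverings coincide.

The sets $E_\pi\cap\mathcal T^\circ$ thus form a locally finite partition of the connected space $\mathcal T^\circ$ into closed subsets. Exactly one of them is nonempty. Since $\mathcal T^\circ$ is dense, $f=\pi^*$ everywhere for that unique class $\pi$. ∎

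*Proof of Corollary 1.2.* A covering of degree $n$ has $g'-1=n(g-1)$, and every degree occurs. Pullback is holomorphic or antiholomorphic according to whether $\pi$ preserves or reverses orientation. Finally, $\pi_1(S)$ has only finitely many subgroups of index $n$. ∎
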